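\documentclass[a4paper]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Hess}{\operatorname{Hess}}
\begin{document}
\title{\textbf{Lagrangian fibrations on symplectic K3 surfaces and a Torelli theorem for integral affine spheres}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a closed symplectic four-manifold which admits a Lagrangian torus fibration with a non-empty set of singular fibers, all of them nodal, carries a Ricci-flat K\"ahler metric whose K\"ahler form is the given symplectic form. No assumption is made on the cohomology class. When the base is a sphere, nodal slides turn it into the base of a special Lagrangian fibration for such a metric. As a consequence, integral affine spheres with focus-focus singularities are classified up to nodal slides by their periods, and the K3 surface has no exotic symplectic form of almost toric type.
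\end{abstract}

\section{Introduction}

\subsection{Background}
The Strominger-Yau-Zaslow conjecture \cite{syz} concerns special Lagrangian torus fibrations of Ricci-flat K\"ahler manifolds. Most of its applications use much less. The mirror constructions of \cite{ks,au}, and the study of twin Lagrangian fibrations in \cite{ly,ll}, rest on a symplectic manifold $(X,\omega)$, a Lagrangian torus fibration $\pi:X\rightarrow B$ and the integral affine structure on $B$. One would like to know how much larger this symplectic setting is than the metric one.

Without singular fibers it is strictly larger. The Kodaira-Thurston manifold, which serves in \cite{ll} as a compact example of a twin Lagrangian fibration, is not K\"ahler. Suppose instead that $X$ is a closed four-manifold and that $\pi$ has singular fibers, all of focus-focus type. Leung and Symington \cite{ls} proved that $X$ is then diffeomorphic to a K3 or an Enriques surface. Their theorem does not identify $\omega$. Whether every symplectic form on the K3 manifold is K\"ahler is a well-known open question, see \cite{do,sa}. Lagrangian fibrations are a natural place to look for a counterexample, because $B$ can be assembled from polygons, with no complex geometry involved.\bigskip

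There is a parallel question about the base. Kontsevich and Soibelman \cite{ks} considered the moduli space of integral affine structures on $S^2$ with 24 focus-focus singularities. Each singularity can be moved along its invariant line, an operation called a \textit{nodal slide} in \cite{sy} and ``moving worms'' in \cite{ks}. Slides preserve a period vector in $\R^{2,18}$, and one asks whether there is any other invariant.

The affine spheres which come from elliptic K3 surfaces are well understood \cite{gw,oo}. Those with integral points correspond to type III degenerations \cite{ef,aet,hk}. The classification of such degenerations up to elementary modifications by Friedman and Scattone \cite{fs} is the closest precedent for Theorem \ref{theorem:torelli} below. It concerns rational periods, and does not extend by continuity: two points of a non-Hausdorff moduli space can be limits of the same sequence. For toric fibrations of rational surfaces, a conjecture of Symington of a similar nature was proved by Schmitz \cite{sc}. This paper answers both questions for arbitrary real periods.

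\subsection{Statement of the results}
\begin{definition}
A nodal Lagrangian fibration of a symplectic four-manifold is a proper map to a surface without boundary, with connected Lagrangian fibers, whose critical points are non-degenerate of focus-focus type and lie in distinct fibers. The critical values are called nodes.
\end{definition}
These are the almost toric fibrations of \cite{sy} without elliptic singularities. Critical points in a common fiber can be separated by nodal slides, so the last condition is harmless.

\begin{theorem}\label{theorem:kahler}
Let $(X,\omega)$ be a closed connected symplectic four-manifold admitting a nodal Lagrangian fibration with at least one node. Then $\omega$ is the K\"ahler form of a Ricci-flat K\"ahler metric, for a complex structure making $X$ a K3 or an Enriques surface.
\end{theorem}

In the K3 case the metric can be chosen so that it also accounts for the fibration.

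\begin{theorem}\label{theorem:special}
Let $\pi:X\rightarrow B$ be a nodal Lagrangian fibration of $(X,\omega)$ with $B\simeq S^2$. There are a hyperk\"ahler metric on $X$ with K\"ahler form $\omega$ and a special Lagrangian nodal fibration $\pi':X\rightarrow B'$, such that the fibers of $\pi$ and $\pi'$ are homologous and $B'$ is obtained from $B$ by nodal slides.
\end{theorem}

Let $F\in H^2(X,\Z)$ be the class of the fibers. The lattice $F^\perp/F$ is isomorphic to the even unimodular lattice $L$ of signature $(2,18)$. The image of $[\omega]$ in $L_\R$ depends only on $B$, up to isometries of $L$. We call it the \textit{period} of $B$.

\begin{theorem}\label{theorem:torelli}
The period defines a bijection
\begin{equation}
\frac{\{\textrm{integral affine structures on }S^2\textrm{ with nodes}\}}{\textrm{isomorphisms and nodal slides}}\longrightarrow\{\mathbf{x}\in L_\R\,|\,\mathbf{x}^2>0\}/O(L).
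\end{equation}
\end{theorem}

The main point is to find a second affine structure on $B$, which plays the role of the Legendre dual of the first. In the SYZ picture it is provided by the holomorphic volume form, and in the literature on toric degenerations it is part of the input. We show that it always exists (Theorem \ref{theorem:dual}). By the Hahn-Banach theorem, an obstruction would be a non-constant convex function on $B$, and this contradicts the maximum principle. The two affine structures then define a nearly integrable complex structure on $X$ tamed by $\omega$, which we correct to an integrable one.

\paragraph{Remark} The duality argument is modeled on those of Sullivan \cite{su}, Harvey-Lawson \cite{hl} and Lamari \cite{la}. The correction of an approximate holomorphic form follows Donaldson \cite{do}. The use of holomorphic curves to follow special Lagrangian tori in dimension four goes back to hyperk\"ahler rotation, see in particular \cite{cjl}. A recent preprint \cite{oa} states that every positive triple of closed two-forms deforms to a hyperk\"ahler triple. That result would replace Section \ref{section:correct} in the proof of Theorem \ref{theorem:kahler}, but we do not use it. We make no claim about symplectic forms which admit no Lagrangian fibration.

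\subsection{Arrangement of this paper}
Section \ref{section:nodal} recalls some facts on nodal fibrations and builds a local model from the Gross fibration. Section \ref{section:dual} produces the dual affine structure. Theorem \ref{theorem:kahler} is proved in Section \ref{section:complex}, and Theorems \ref{theorem:special} and \ref{theorem:torelli} in Section \ref{section:deform}. Section \ref{section:app} contains two applications.

\section{Nodal Lagrangian fibrations}\label{section:nodal}

\subsection{Integral affine surfaces with nodes}\label{section:affine}
The \textit{nodal plane} $\mathcal{C}$ is $\R^2$, with the integral affine structure on $\R^2\setminus0$ given by two charts:
\begin{equation}\label{eq:plane}
(x_1,x_2)\textrm{ off }\{x_1=0,x_2\geq0\},\qquad\big(x_1,x_2+\max(x_1,0)\big)\textrm{ off }\{x_1=0,x_2\leq0\}.
\end{equation}
The origin is the node and $\{x_1=0\}$ is the \textit{axis}. Positive dilations act on $\mathcal{C}$. An integral affine surface with nodes is a surface locally modeled on $\mathcal{C}$, and we write $B^\circ$ for the complement of the nodes in $B$. Translation parts of the transition maps are arbitrary real vectors. A nodal slide replaces the origin in (\ref{eq:plane}) by another point of the axis within the same chart.

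Action coordinates give the base of a nodal Lagrangian fibration such a structure. We use the following known results.

\begin{lemma}[Symington \cite{sy}; see \cite{ev}, Chapter 8]\label{lemma:sym}
Let $X_0\rightarrow D_0$ and $X_1\rightarrow D_1$ be nodal Lagrangian fibrations over open discs with one node each, and let $D_0\rightarrow D_1$ be an isomorphism of integral affine surfaces with nodes. For any neighborhood $V$ of the node, there is a symplectomorphism $X_0\rightarrow X_1$ covering this isomorphism over $D_0\setminus V$.
\end{lemma}

\begin{lemma}[Leung-Symington \cite{ls}, Moishezon \cite{mo}]\label{lemma:ls}
If a closed connected symplectic four-manifold has a nodal Lagrangian fibration with at least one node, the base is $S^2$ or $\R P^2$. Over $S^2$ the fibration is topologically that of an elliptic K3 surface with 24 nodal fibers. In particular the fiber class $F$ is primitive and the monodromy group is $SL_2(\Z)$.
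\end{lemma}

Every integral affine sphere with nodes $B$ is the base of a nodal Lagrangian fibration: glue the local model below to the cotangent torus bundle of $B^\circ$. Let $\Lambda\subset TB^\circ$ be the integral lattice and $\iota:B^\circ\hookrightarrow B$ the inclusion. The Leray spectral sequence identifies $F^\perp/F$ with $H^1(B,\iota_\ast\Lambda)$, and $[\omega]$ with the class which records the translation part of the affine holonomy, see \cite{ks}. Thus the period $\mathbf{x}$ depends only on $B$, it is unchanged by slides, and $\mathbf{x}^2=\int_X\omega^2>0$. Adding to $\omega$ the pullback of a two-form supported in $B^\circ$ changes $[\omega]$ by an arbitrary multiple of $F$ and does not change $B$.

\subsection{The local model}\label{section:local}
Consider the affine conic bundle
\begin{equation}
Y=\{(u,v,z)\in\C^2\times\C^\ast\,|\,uv=1+z\},\qquad\Omega_Y=d\log u\wedge d\log z,
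\end{equation}
with the circle action $(e^{i\tau}u,e^{-i\tau}v,z)$. For an invariant symplectic form with moment map $\mu$, the map $(\mu,\log|z|)$ is the fibration studied in \cite{gr,au,ll}. We need a symplectic form for which it is conical at infinity.

\begin{proposition}\label{proposition:local}
There are an exact symplectic form $\omega_Y=d\lambda$ on $Y$, a nodal Lagrangian fibration $\pi_G:Y\rightarrow\mathcal{C}$ inducing the affine structure (\ref{eq:plane}), and a function $\varphi$ on $\mathcal{C}$ with the following properties. We write $|x|=\sqrt{\varphi}$.
\begin{itemize}
\item[(a)] $\varphi$ is homogeneous of degree 2. Away from the node it is positive and smooth, with positive definite Hessian.
\item[(b)] $\omega_Y$ tames the complex structure, and $\im\Omega_Y$ vanishes on the fibers of $\pi_G$.
\item[(c)] For large $|x|$ there are angle coordinates $\theta_j$, compatible with the changes of affine chart, such that $\lambda=x_1d\theta_1+x_2d\theta_2$ and
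\begin{equation}\label{eq:asymp}
\Omega_Y=(da_1+id\theta_1)\wedge(da_2+id\theta_2)+d(G\,d\chi),\qquad a_j=\partial\varphi/\partial x_j.
\end{equation}
Here $\chi$ is a function on the base, and $G\,d\chi$ and each of its derivatives are $O(e^{-c|x|})$ for some $c>0$.
\end{itemize}
\end{proposition}
\begin{proof}
\textit{The semi-flat model.} Take two copies of $(\C^\ast)^2$, with coordinates $(\tilde u,z)$ and $(\tilde v,z)$. Remove $\{|z|=1,|\tilde u|\leq1\}$ from the first and $\{|z|=1,|\tilde v|\leq1\}$ from the second. Glue them by $\tilde u\tilde v=1$ over $|z|<1$ and by $\tilde u\tilde v=z$ over $|z|>1$. The result $W$ carries the form $\Omega_W=d\log\tilde u\wedge d\log z=-d\log\tilde v\wedge d\log z$. It is a torus bundle over a punctured plane, on which the functions $s=\log|\tilde u|$, $t=\log|\tilde v|$, $r=\log|z|$ satisfy $s+t=\max(r,0)$. Let $\ell_u=\{r=0,s>0\}$ and $\ell_v=\{r=0,t>0\}$. Then $(s,r)$ is an affine chart off $\ell_v$, and $(-t,r)$ is one off $\ell_u$. Let $(\theta_1,\theta_2)$ be $(\arg\tilde u,\arg z)$ and $(-\arg\tilde v,\arg z)$ in the respective charts.

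Choose an even smooth function $b$ which is positive on $(-1,1)$ and zero elsewhere, and set
\begin{equation}
\psi(y,r)=\int\max(y+kr,0)^2\,b(k)\,dk,\qquad\varphi=r^2+\psi(s-r/2,r)+\psi(t,r).
\end{equation}
The function $\psi$ is convex and is smooth off the origin. It vanishes for $y\leq-|r|$, and $\partial_y^2\psi>0$ for $y>-|r|$. So the second term of $\varphi$ vanishes near $\ell_v$ and the third near $\ell_u$, which shows that $\varphi$ is smooth and convex in both charts. Since $(s-r/2)+t=|r|/2$, one of $s-r/2$ and $t$ is non-negative. Hence the Hessian of $\varphi$ is positive definite. Put $\lambda_W=d^c\varphi=x_1d\theta_1+x_2d\theta_2$, where $(x_1,x_2)$ is the gradient of $\varphi$ in the chart.

\textit{Comparison with $Y$.} The involution $\sigma(u,v,z)=(u/z,v,1/z)$ acts on $Y$, and by the same formula on $W$. It commutes with the circle action and preserves $\varphi$. All choices below are made invariant under $\sigma$ and the circle. Let $\chi$ be a smooth function on the base of $W$, homogeneous of degree 0, equal to 0 near $\ell_u$ and to 1 near $\ell_v$. Put $w=z$ for $|z|<1$ and $w=1/z$ for $|z|>1$. The formulas
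\begin{equation}
u=\tilde u(1+w)^\chi,\qquad v=\tilde v(1+w)^{1-\chi}
\end{equation}
extend across $\ell_u$ and $\ell_v$, where they read $u=\tilde u$ and $v=\tilde v$. On the support of $d\chi$, the function $w$ is exponentially small in $|s|+|r|$. So they identify the complement of a compact set in $Y$ with the end of $W$, and the two complex structures differ by an exponentially small amount. Moreover
\begin{equation}
\Omega_Y-\Omega_W=\log(1+w)\,d\chi\wedge d\log z=d(G\,d\chi),
\end{equation}
where $G=O(w)$ is the primitive of $-\log(1+w)\,d\log z$ which vanishes at $w=0$.

In particular $\varphi$ is a strictly plurisubharmonic exhaustion of $Y$ outside a compact set. Let $q=|u|^2+|u/z|^2+|v|^2+r^2$. For $C$ large and then $\delta$ small, the regularized maximum of $\varphi$ and $C+\delta q$ on $\{\varphi\leq C+2\}$ defines a strictly plurisubharmonic function $\Phi$ on $Y$. It equals $C+\delta q$ on a large compact set and $\varphi$ outside a larger one. At infinity $d^c\Phi-\lambda_W$ is exponentially small. Let $\lambda$ be obtained by interpolating from $d^c\Phi$ to $\lambda_W$ far enough out. Then $\omega_Y=d\lambda$ tames the complex structure of $Y$.

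\textit{The fibration.} Let $\mu$ be the contraction of $\lambda$ with the generator of the circle action. It equals $x_1$ at infinity. By tameness it increases strictly from $-\infty$ to $+\infty$ along the radial direction of each conic $\{z=\mathrm{const}\}$. Hence $(\mu,r)$ is a proper map with connected fibers, whose only critical point is the fixed point $(0,0,-1)$. There $\mu$ is a multiple of $2|u|^2-|v|^2$ and $r=-\re(uv)$ to second order, so the singularity is of focus-focus type. The fibers are Lagrangian, since they are invariant surfaces in level sets of $\mu$. On them $\Omega_Y$ is real, as both $d\log u$ on the orbit and $d\log z$ are imaginary. This proves (b).

As action coordinates take $x_1=\mu$ and the period $x_2$ of $\lambda/2\pi$ over the loop on which $\arg z$ winds once, with $\arg u$ constant if $\mu\geq0$ and $\arg v$ constant if $\mu\leq0$. The two definitions agree on $\mu=0$, where the orbits have period zero. At the node $x_2=0$, because $\sigma$ preserves $\lambda$ and reverses the generator of the first homology of the singular fiber. Along each level set of $\mu$, the function $x_2$ is strictly monotone, and at infinity it is $\partial_r\varphi$. So $(x_1,x_2)$ is a homeomorphism from the base to $\R^2$. The gluing rules of $W$ show that the affine charts are (\ref{eq:plane}).

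By homogeneity, the gradient of $\varphi$ identifies the whole base of $W$ with $\mathcal{C}\setminus0$. A convex function of degree 2 equals its Legendre transform under this identification. This gives (a), and shows that the logarithmic coordinates of $W$ are $a_j=\partial\varphi/\partial x_j$, which gives (c).
\end{proof}

At infinity the Liouville flow of $\lambda$ dilates $x$ and fixes $\theta$. In particular it is complete.

\section{The dual affine structure}\label{section:dual}
Let $B$ be an integral affine surface with nodes, and $\nabla$ the flat connection on $B^\circ$. We view a bilinear form on $B^\circ$ as a one-form with values in $T^\ast B^\circ$, and write it as $\xi=\sum_j\xi_j\otimes dx_j$ in an affine chart. It is \textit{closed} if $d\xi_j=0$, so that locally $\xi_j=da_j$. It is \textit{positive} if $\xi(v,v)>0$ for all $v\neq0$. We do not require $\xi$ to be symmetric. If $\xi$ is closed and positive, the functions $(a_1,a_2)$ are the charts of a second affine structure, with dual linear holonomy. The basic example is $\Hess\varphi=\nabla d\varphi$ on $\mathcal{C}$.

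\begin{theorem}\label{theorem:dual}
Let $B$ be a closed connected integral affine surface with nodes such that $H^1(B,\R)=0$. There is a closed positive bilinear form $\xi$ on $B^\circ$ which equals $\Hess\varphi$ near each node.
\end{theorem}

We begin with a maximum principle.

\begin{lemma}\label{lemma:max}
Let $B$ be as in the theorem, and let $\vartheta$ be a closed distributional one-form on $B^\circ$ such that $\nabla\vartheta$ is positive semi-definite. Then $\vartheta=0$.
\end{lemma}
\begin{proof}
Locally $\vartheta=dh$, where $h$ is a convex function. Near a node, choose branches $h^\pm$ on the two open half-discs $\{\pm x_1>0\}$. Each is convex in $(x_1,x_2)$ and extends continuously to the axis minus the node. As $x_1\rightarrow0$, the convex functions $h^\pm(x_1,\cdot)$ therefore converge to a finite limit at every $x_2\neq0$. This forces locally uniform convergence on the whole interval, with a convex limit. So $h^\pm$ extend continuously to the node and are convex along the axis.

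Normalize $h^+=h^-$ on the upper half-axis. On the lower half-axis they differ by a constant, which is zero by continuity at the node. Hence $\vartheta$ has no period around any node. As $H^1(B,\R)=0$, it is the differential of a continuous function $h$ on $B$.

The maximum of $h$ is attained. If it is attained at a node, then $h$ is constant along the axis near that node, so it is also attained in $B^\circ$. A convex function is constant near an interior maximum, and $B^\circ$ is connected. Thus $h$ is constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:dual}]
Cut off $\varphi$ near each node and let $\zeta$ be the sum of the Hessians of the resulting functions. It is closed, and equals $\Hess\varphi$ on a small open disc around each node. Let $K$ be the complement of these discs. Choose an exhaustion $K\subset K_1\subset K_2\subset\cdots$ of $B^\circ$ by compact sets. It suffices to find, for some $n$, a closed form $\xi'$ supported in $K_n$ such that $\zeta+\xi'$ is positive on $K_n$.

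Suppose there is none. Let $S$ be the unit tangent bundle of $B^\circ$ for an auxiliary metric. The functions $v\mapsto(\zeta+\xi')(v,v)$ form an affine subspace of $C^0(S|K_n)$ which misses the open cone of positive functions. By the Hahn-Banach theorem there is a non-zero positive measure $m_n$ on $S|K_n$ such that
\begin{equation}\label{eq:hb}
\int\zeta(v,v)\,dm_n\leq0,\qquad\int\xi'(v,v)\,dm_n=0\quad\textrm{for all closed }\xi'\textrm{ supported in }K_n.
\end{equation}
Since $\zeta$ is positive off $K$, the measure $m_n$ has non-zero mass over $K$. Normalize this mass to be 1. The inequality in (\ref{eq:hb}) then bounds the integral of $\zeta(v,v)$ over the complement of $K$ by $\max_{S|K}|\zeta(v,v)|$. So the $m_n$ are uniformly bounded on compact subsets of $S$. A subsequence converges weakly to a positive measure $m$. It has mass at least 1 over $K$, and it annihilates every compactly supported closed form $\xi'$.

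Push $v\otimes v\,m$ forward to $B^\circ$. In an affine chart we get a non-zero positive semi-definite symmetric matrix of measures $(T^{jk})$. Using the parallel area density, form the cofactor matrix
\begin{equation}
H=\begin{pmatrix}T^{22}&-T^{12}\\-T^{12}&T^{11}\end{pmatrix}.
\end{equation}
It is a globally defined distributional bilinear form, again symmetric and positive semi-definite. View it as a one-form with values in $T^\ast B^\circ$. Then $\int\xi'(v,v)\,dm=\int\xi'\wedge H$, where the wedge product is taken both on the form part and on the coefficients. No orientation is needed, since it enters twice. Thus $H$ annihilates all compactly supported closed forms. By de Rham's theorem and Poincar\'e duality with coefficients in the flat bundle $T^\ast B^\circ$, it is exact: $H=\nabla\vartheta$ for a distributional one-form $\vartheta$. The symmetry of $H$ says that $d\vartheta=0$. Lemma \ref{lemma:max} gives $H=0$, a contradiction.
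\end{proof}

\paragraph{Remark} The hypothesis on $H^1(B,\R)$ cannot be dropped. On the torus $\R^2$ modulo the maps $(x_1,x_2+1)$ and $(x_1+1,x_2+x_1)$, which is a base of the Kodaira-Thurston manifold, the form $dx_2-x_1dx_1$ is globally defined and closed. Its covariant derivative is semi-definite and non-zero.

\section{Complex structures}\label{section:complex}

\subsection{Positive triples}\label{section:triples}
A \textit{positive triple} on an oriented four-manifold is a triple of closed two-forms whose span is a positive definite three-plane for the wedge product at every point. We recall some linear algebra, see \cite{do}. A positive triple $(\omega,\eta,\tau)$ determines a metric, with volume form $\omega^2/2$, in which the three forms are self-dual. The pair $(\omega,\eta)$ determines an almost complex structure $J$ up to sign, whose complex lines are the planes on which $\omega$ and $\eta$ both vanish. It has $c_1(J)=0$, and we fix its sign so that $\tau$ tames it.

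A closed complex two-form $\Omega$ with $\Omega^2=0$ and $\Omega\wedge\overline\Omega>0$ is holomorphic for a unique integrable complex structure $I$. The triple $(\omega,\re\Omega,\im\Omega)$ is then positive if and only if $\omega$ tames $I$ or $-I$.

\subsection{Gluing}\label{section:glue}
Let $\pi:X\rightarrow B$ be as in Theorem \ref{theorem:kahler}. We assume for now that $B\simeq S^2$, and indicate the changes for $\R P^2$ at the end of the section. Take $\xi$ from Theorem \ref{theorem:dual}. Choose $\rho$ so that $\xi=\Hess\varphi$ on disjoint discs $D_p=\{|x|<2\rho\}$ around the nodes $p$.

Fix a small $\varepsilon_0>0$. Lemma \ref{lemma:sym} identifies $(\pi^{-1}(D_p),\omega/\varepsilon_0)$ with $\pi_G^{-1}\{|x|<2\rho/\varepsilon_0\}$, compatibly with the fibrations over the annulus $\{\rho<|x|<2\rho\}$. We take $\varepsilon_0$ so small that Proposition \ref{proposition:local}(c) applies there. This transports the coordinates $\theta_j$ to $X$ over the annulus. Composing with the Liouville flow, we obtain for every $\varepsilon\leq\varepsilon_0$ a symplectomorphism
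\begin{equation}\label{eq:ident}
\big(\pi^{-1}(D_p),\omega/\varepsilon\big)\cong\pi_G^{-1}\{|x|<2\rho/\varepsilon\},
\end{equation}
which over the annulus is $(x,\theta)\mapsto(x/\varepsilon,\theta)$. Replace $\pi$ by $\pi_G$ over each $D_p$. This gives a nodal Lagrangian fibration $\pi_\varepsilon$ of $(X,\omega)$ with the same base $B$.

Let $B_0$ be the complement of the discs $\{|x|\leq\rho\}$. Over $B_0$, our manifold is a torsor under a flat bundle of tori. Near the ends of $B_0$, the forms $d\theta_j$ define a flat connection on it. Extend it to a connection $(\Theta_1,\Theta_2)$ over $B_0$. The curvature defines a class in $H^2_c(B_0,T^\ast B_0)$. This group is dual to the space of parallel vector fields, which is zero by Lemma \ref{lemma:ls}. So we may choose the extension to be flat, and then
\begin{equation}
\omega=dx_1\wedge\Theta_1+dx_2\wedge\Theta_2+\pi^\ast\beta
\end{equation}
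for a compactly supported two-form $\beta$ on $B_0$. Neither $\Theta$ nor $\beta$ depends on $\varepsilon$.

Fix a large $R$ and let $\varepsilon<\rho/2R$. Let $\kappa_R$ be a standard cutoff function of $|x|$ on $\mathcal{C}$, equal to 0 for $|x|\leq R$ and to 1 for $|x|\geq2R$. Define
\begin{equation}\label{eq:approx}
\Omega'=\begin{cases}(\varepsilon^{-1}\xi_1+i\Theta_1)\wedge(\varepsilon^{-1}\xi_2+i\Theta_2)&\textrm{over }B_0,\\ \Omega_Y-d(\kappa_RG\,d\chi)&\textrm{over }D_p,\textrm{ using (\ref{eq:ident}).}\end{cases}
\end{equation}
The two expressions agree on the overlap, by (\ref{eq:asymp}) and the homogeneity of $\varphi$. So $\Omega'$ is a closed two-form on $X$, and $\im\Omega'$ vanishes on the fibers of $\pi_\varepsilon$.

\begin{lemma}\label{lemma:approx}
For $R$ large and then $\varepsilon$ small, $(\omega/\varepsilon,\re\Omega',\im\Omega')$ is a positive triple. The following bounds for its metric are independent of $R$ and $\varepsilon$: a positive lower bound on the injectivity radius and on the Gram matrix of the triple, and upper bounds on each covariant derivative of the curvature and of the triple. Moreover $\|\Omega'\wedge\Omega'\|_{H^3}\rightarrow0$ as $R\rightarrow\infty$, uniformly in $\varepsilon$. Here $H^3$ is the $L^2$ Sobolev norm.
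\end{lemma}
\begin{proof}
Over $B_0$, use a fixed finite atlas of coordinates $x_j$ and $\theta_j$ with $d\theta_j=\Theta_j$. In the rescaled coordinates $(\hat x,\theta)=(x/\varepsilon,\theta)$, the form $\Omega'$ has uniformly bounded coefficients and derivatives. The same holds for
\begin{equation}
\omega/\varepsilon=d\hat x_1\wedge d\theta_1+d\hat x_2\wedge d\theta_2+\varepsilon\beta_{12}\,d\hat x_1\wedge d\hat x_2.
\end{equation}
The complex structure of $\Omega'$ has holomorphic coordinates $\hat a_j+i\theta_j$, where $d\hat a_j=\xi_j/\varepsilon$. Let $M=\partial\hat x/\partial\hat a$, and let a tangent vector $e$ have components $(e',e'')$ in the coordinates $(\hat a,\theta)$. Then
\begin{equation}
\varepsilon^{-1}\omega(e,Ie)=\langle Me',e'\rangle+\langle Me'',e''\rangle+O(\varepsilon)|e|^2.
\end{equation}
This is uniformly positive, because $\xi$ is positive on the closure of $B_0$.

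The same computation applies on the end of $Y$. There the coefficients are homogeneous of degree 0, up to exponentially small terms. On the remaining compact part of $Y$, the triple is fixed and positive. This proves the bounds. Finally, $\Omega'\wedge\Omega'$ is supported in the regions $R\leq|x|\leq2R$ of the local models. These have volume $O(R^2)$, and on them the form and its derivatives are $O(e^{-cR})$.
\end{proof}

\subsection{Correction of the holomorphic form}\label{section:correct}
The diameter of $X$ tends to infinity as $\varepsilon\rightarrow0$. This causes no difficulty, since in dimension four the relevant estimate does not involve any eigenvalue.

\begin{lemma}\label{lemma:correct}
There are $\delta,C>0$, depending only on the bounds of Lemma \ref{lemma:approx}, with the following property. If $\|\Omega'\wedge\Omega'\|_{H^3}<\delta$, there is a smooth closed complex two-form $\alpha$ with
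\begin{equation}
(\Omega'+\alpha)^2=0,\qquad\|\alpha\|_{C^0}\leq C\|\Omega'\wedge\Omega'\|_{H^3}.
\end{equation}
Its cohomology class is a combination of the classes of $\omega$, $\re\Omega'$ and $\im\Omega'$.
\end{lemma}
\begin{proof}
By Hodge theory, a self-dual form $\gamma$ can be written as $\gamma_0+d^+\nu$, with $\gamma_0$ harmonic and self-dual. Set $P\gamma=\gamma_0+d\nu$. This is a closed form with self-dual part $\gamma$. Since $\int d\nu\wedge d\overline\nu=0$, the two parts of $d\nu$ have equal norms, so $\|P\gamma\|_{L^2}\leq\sqrt2\|\gamma\|_{L^2}$. Also $\ast P\gamma=2\gamma-P\gamma$, so $d\ast P\gamma=2d\gamma$. Summing the local elliptic estimates for $d+d^\ast$ gives $\|P\gamma\|_{H^3}\leq C\|\gamma\|_{H^3}$, with a constant depending only on the local geometry.

We look for $\alpha=P(h\overline{\Omega'})$, with $h$ a complex function. As $\Omega'$ is self-dual, $\Omega'\wedge\alpha=h\,\Omega'\wedge\overline{\Omega'}$, and the equation becomes
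\begin{equation}
h=-\frac{\Omega'\wedge\Omega'+P(h\overline{\Omega'})\wedge P(h\overline{\Omega'})}{2\,\Omega'\wedge\overline{\Omega'}}.
\end{equation}
In dimension four $H^3$ is an algebra and embeds in $C^{0,1/2}$, with constants depending only on the local geometry. For small $\delta$ the right hand side is therefore a contraction on a ball of radius $C\|\Omega'\wedge\Omega'\|_{H^3}$. This gives $\alpha$.

The equations $d\alpha=0$ and $\alpha^+=h\overline{\Omega'}$, with $h$ expressed in terms of $\alpha$ as above, are elliptic for small $\alpha$. So $\alpha$ is smooth. The last statement holds because $b^+(X)=3$, so the triple spans the harmonic self-dual forms.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:kahler}]
Choose $R$ and $\varepsilon$ so that Lemma \ref{lemma:correct} applies, with $\alpha$ so small that $(\omega,\re\Omega,\im\Omega)$ is a positive triple for $\Omega=\Omega'+\alpha$. Conjugating $\Omega$ if necessary, we obtain a complex structure $I$ tamed by $\omega$. The surface $(X,I)$ is a K3 surface, hence K\"ahler \cite{hu}.

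Write $[\omega]=k+[\re(c\Omega)]$, with $k$ of type $(1,1)$ and $c\in\C$. The form $\omega-\re(c\Omega)$ represents $k$ and tames $I$. Hence $k^2>0$, and $k$ is positive on every curve and on every K\"ahler class. These conditions characterize the K\"ahler classes of a K3 surface (\cite{hu}, Chapter 8). Let $\omega_I$ be the Ricci-flat K\"ahler form in $k$, and put
\begin{equation}\label{eq:omega1}
\omega_1=\omega_I+\re(c\Omega).
\end{equation}
This is a parallel self-dual form of a hyperk\"ahler metric. After rescaling the metric, it is the K\"ahler form of one of its complex structures. The forms $\omega$ and $\omega_1$ are cohomologous and both tame $I$. So the segment between them consists of symplectic forms, and Moser's theorem gives an isotopy taking $\omega_1$ to $\omega$.

If $B\simeq\R P^2$, Theorem \ref{theorem:dual} still applies. The connection $\Theta$ exists for the same reason, applied on the double cover of $B$. The form (\ref{eq:approx}) now takes values in the orientation line of $B$. So it is a form on the double cover $\widetilde X$, a K3 manifold, and the deck involution changes its sign. The same is true of $\alpha$, by uniqueness of the fixed point. Thus the involution is holomorphic and $c=0$. The form $\omega_I$ is invariant by uniqueness of the Ricci-flat metric, and the isotopy can be taken equivariant. Everything descends to the Enriques surface $X$.
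\end{proof}

\section{Deformation of the fibration}\label{section:deform}
In this section $X$ is the K3 manifold and $F\in H^2(X,\Z)$ is primitive with $F^2=0$. A \textit{root} is an integral class of square $-2$. Our tool is the following continuity statement.

\begin{proposition}\label{proposition:cont}
Let $(\omega_s,\eta_s,\tau_s)$, $s\in[0,1]$, be a path of positive triples such that $[\omega_s]$ is constant and $F\cdot[\omega_s]=F\cdot[\eta_s]=0$. Let $J_s$ be the almost complex structure of $(\omega_s,\eta_s)$. Assume that:
\begin{itemize}
\item[(i)] for each $s$, every $J_s$-holomorphic cycle in the class $F$ is a single irreducible curve of multiplicity one;
\item[(ii)] for $s=0,1$, these curves are the fibers of a nodal Lagrangian fibration of $(X,\omega_s)$ with base $B_s$.
\end{itemize}
Then $B_1$ is obtained from $B_0$ by nodal slides.
\end{proposition}

Curves in the class $F$ have bounded area, since $\tau_s$ tames $J_s$. By Gromov compactness, (i) is preserved under small perturbations of the path. By positivity of intersections, two distinct curves in the class $F$ are disjoint. By the adjunction formula, each is an embedded torus, an immersed sphere with one transverse double point, or a sphere with one critical point.

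\subsection{Holomorphic curves in the fiber class}
\begin{lemma}\label{lemma:cusp}
After a small perturbation of $(\omega_s,\eta_s)$ by exact forms, vanishing for $s$ near 0 and 1, all $J_s$-spheres in the class $F$ are immersed.
\end{lemma}
\begin{proof}
By (ii) and compactness this already holds for $s$ near 0 and 1. We follow the argument of \cite{oz} for generic immersedness, taking into account two constraints on $\overline\partial$. Since $\omega_s$ and $\eta_s$ are anti-invariant under $J_s$, for any map $f:S^2\rightarrow X$ the forms $f^\ast\omega_s$ and $f^\ast\eta_s$ are bilinear in $\partial f$ and $\overline\partial f$. If $f$ represents $F$, their integrals vanish. So $\overline\partial f$ lies in the kernel $\mathcal{E}_f$ of two linear functionals on the space of $(0,1)$-forms, which are independent when $f$ is close to a non-constant holomorphic map. As a section of $\mathcal{E}$, the operator $\overline\partial$ has index $4+2$, and index 0 modulo reparametrizations.

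Consider the universal space of tuples consisting of a perturbation, a value of $s$, a simple holomorphic sphere $f$ and a point $z_0$ with $\partial f(z_0)=0$. We claim that it is cut out transversally. Let $D\subset S^2\setminus z_0$ be a small disc on which $f$ is an embedding, disjoint from the rest of the image. Pointwise, every variation of $J_s$ is induced by a variation of $(\omega_s,\eta_s)$. A two-form given along $f(D)$, with compact support, extends to an exact form supported nearby as soon as its integral over $f(D)$ is zero. Differentiating the bilinear identities above shows that these two integrals are the two functionals. Hence exact perturbations produce every element of $\mathcal{E}_f$ supported in $D$.

An element of the cokernel consists of a distribution $\zeta$, defined modulo the two functionals, and a vector $e$ dual to $\partial f(z_0)$. By the above we may assume that $\zeta=0$ on $D$. Since $\zeta$ solves the adjoint equation away from $z_0$, unique continuation shows that it is supported at $z_0$. The adjoint equation equates an expression whose leading term is $\overline\partial\zeta$ with $e$ times the $\partial$-derivative of the Dirac mass. Comparing the terms of highest order gives $\zeta=0$ and $e=0$. This proves the claim.

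By the Sard-Smale theorem, for a generic perturbation the triples $(s,f,z_0)$ modulo reparametrization form a manifold of dimension $1+0+2-4<0$.
\end{proof}

Make this perturbation. Denote by $B_s$ the set of $J_s$-curves in the class $F$, with the Hausdorff metric. It is compact.

\begin{lemma}\label{lemma:fib}
The curves in $B_s$ are the fibers of a continuous surjection $X\rightarrow B_s$. Finitely many of them are spheres, and these vary smoothly with $s$. Away from the spheres the map is a smooth torus bundle, depending smoothly on $s$.
\end{lemma}
\begin{proof}
We use McLean's deformation theory \cite{mc}. For an immersed curve $C$, the map $v\mapsto\vartheta=\iota_v\omega_s|_C$ identifies the normal bundle with $T^\ast C$. We have $\iota_v\eta_s|_C=A\vartheta$, for an endomorphism $A$ without real eigenvalues. The equations $\omega_s|_C=\eta_s|_C=0$ take values in pairs of exact forms, and their linearization is $\vartheta\mapsto(d\vartheta,d(A\vartheta))$. The scalar operator $h\mapsto d(A\,dh)$ is elliptic. Its kernel is the constants and its image is the exact forms. So the linearization is surjective, with kernel isomorphic to $H^1(C,\R)$.

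Thus the spheres are isolated and persist as $s$ varies, and by compactness there are finitely many. The tori also persist, and move in smooth two-parameter families. A non-zero element of the kernel has no zeros, since its zeros count positively and the normal bundle is trivial. So these families foliate open sets.

For fixed $s$, the union of the tori is open. It is closed in the complement of the spheres, which is connected. So if there is one torus, the curves cover $X$. Conversely, if the curves cover $X$ then there is a torus. The first condition is open in $s$ and the second is closed, and both hold at $s=0$.
\end{proof}

The tori are Lagrangian for $\omega_s$. So the complement of finitely many points in $B_s$ is an integral affine surface.

\subsection{The affine structure near a singular curve}
\begin{lemma}\label{lemma:node}
Each singular point of $B_s$ has a neighborhood isomorphic to a neighborhood of the node of $\mathcal{C}$. These charts can be chosen to vary continuously with $s$.
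\end{lemma}
\begin{proof}
Let $p\in B_s$ correspond to a sphere $C$, and let $N$ be a regular neighborhood of $C$. Then $H_1(N)\cong\Z$, and $H_2(N)$ is generated by $C$. So $\omega_s=d\lambda$ and $\eta_s=d\lambda'$ on $N$.

Tori $T$ converging to $C$ do so smoothly and with multiplicity one away from the double point. In a small ball around it, $T$ is an embedded surface of Euler characteristic zero bounded by a Hopf link, hence an annulus. Let $\delta$ be the core of this annulus, and let $\gamma$ be a loop on $T$ mapping to a fixed generator of $H_1(N)$. Orient $\delta$ so that $\delta\cdot\gamma=1$, and set
\begin{equation}
x_1=\frac1{2\pi}\int_\delta\lambda,\qquad y=\frac1{2\pi}\int_\delta\lambda',\qquad x_2=\frac1{2\pi}\int_\gamma\lambda.
\end{equation}
The function $x_2$ is defined modulo $\Z x_1$. By Gromov convergence, as $T\rightarrow C$ the pair $w=(x_1,y)$ tends to 0, and on $\{x_1=0\}$ the function $x_2$ tends to the corresponding period $c$ of $C$. Every non-zero combination of $\omega_s$ and $\eta_s$ is symplectic with Lagrangian fibers, so its period over $\delta$ has non-zero differential. Hence $w$ is a local diffeomorphism away from $p$.

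In particular $w^{-1}(0)$ is countable. Choose a compact neighborhood of $p$ whose boundary avoids it. Over a small punctured disc, $w$ is then a finite covering. Only one component of this covering accumulates at $p$, since $C$ does not separate its connected neighborhoods. So $p$ has a disc neighborhood $V$, on which $w$ is topologically a power map of some degree $k\geq1$.

For $s'$ near $s$, the circle of tori $\partial V$ persists and bounds a region $V'\subset B_{s'}$ with one singular point. We may arrange that $w$ makes $V'$ a covering of a disc of degree $k$, with connected boundary and at most one branch point. Such a covering is a power map. So $k$ is locally constant in $s$. It equals 1 for $s=0$, since near a focus-focus point the level set $\{x_1=0\}$ is a single arc. Thus $k=1$ always.

Therefore $\{x_1=0\}$ cuts $V$ into two half-discs, each foliated by level arcs of $x_1$. On each half-disc choose a branch of $x_2$. It is strictly monotone along the level arcs and continuous up to $\{x_1=0\}\setminus p$, where it tends to $c$ at $p$. By monotonicity it is continuous at $p$ as well. So $(x_1,x_2-c)$ maps each half-disc homeomorphically onto a half-neighborhood of the origin. The two halves are glued along two rays, by integral shears fixing the axis. The product of the shears is the monodromy, which does not depend on $s$. Hence the gluing is that of (\ref{eq:plane}). All of these functions depend continuously on $s$.
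\end{proof}

\begin{proof}[Proof of Proposition \ref{proposition:cont}]
By Lemmas \ref{lemma:fib} and \ref{lemma:node}, the $B_s$ form a continuous family of integral affine spheres with nodes. Their affine holonomy is constant: the linear part is discrete, and the translation part is given by periods of $\omega_s$.

Fix $s$ and remove from $B_s$ a small rectangle around each node. Nearby affine structures with the same holonomy are isotopic on compact subsets (the Ehresmann-Thurston principle). So for $s'$ near $s$, the resulting compact surface embeds affinely in $B_{s'}$, close to the identity. In the charts of Lemma \ref{lemma:node}, the complement of its image consists of the same rectangles. The axis of each is unchanged, being the fixed line of the holonomy around the rectangle. Only the position of the node on the axis may differ. So $B_{s'}$ is obtained from $B_s$ by slides, and compactness of $[0,1]$ finishes the proof.
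\end{proof}

\subsection{Proofs of Theorems \ref{theorem:special} and \ref{theorem:torelli}}
We use the Torelli theorem and the surjectivity of the period map for K3 surfaces \cite{hu}, and two standard facts on elliptic K3 surfaces \cite{fm,hu}. First, a K3 surface whose Picard lattice is $\Z F$ has an elliptic fibration with fiber class $\pm F$. Second, among the periods orthogonal to $F$ and to no root, those for which this fibration has a cuspidal fiber form a proper analytic subset. Nodal fibers are of focus-focus type for the real part of the holomorphic form.

Let $\mathbf{w}\in F^\perp_\R$ have positive square. Call a positive two-plane $\Pi$ with $\mathbf{w}\in\Pi\subset F^\perp_\R$ \textit{generic} if the integral classes orthogonal to it are the multiples of $F$, and the elliptic K3 surface with period plane $\Pi$ has only nodal singular fibers. The planes containing $\mathbf{w}$ form a maximally totally real submanifold of the 19-dimensional period domain of $F^\perp$. So they meet the cuspidal locus in a nowhere dense set. Any integral class outside $\Z F$ is orthogonal to a nowhere dense set of them. Hence generic planes are dense.

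\begin{proof}[Proof of Theorem \ref{theorem:special}]
We join the triple of Section \ref{section:glue} to a hyperk\"ahler triple in three steps. At the start $\eta=\im\Omega'$, and $\tau=\pm\re\Omega'$ is positive on $F$. The fibers of $\pi_\varepsilon$ are $J$-holomorphic, because $\omega$ and $\eta$ vanish on them. By positivity of intersections they are the only cycles in the class $F$.

First add to $\im\Omega'$ a small closed form with class in $F^\perp_\R$, so that $[\omega]$ and $[\im\Omega']$ span a generic plane $\Pi$. Condition (i) is open, so it holds along this segment. Lemma \ref{lemma:correct} still applies to the new form $\Omega'$.

Next follow the path $\Omega'+s\alpha$, keeping $\omega$ fixed. The classes of the triple span a fixed positive three-plane, by Lemma \ref{lemma:correct}. The class $F$ is not orthogonal to it, since its orthogonal complement is negative definite. So the period of $\Omega'+s\alpha$ over $F$ never vanishes. Multiply the form by a continuous phase which makes this period real, and take $\eta_s$ and $\pm\tau_s$ to be the imaginary and real parts. Then $[\omega]$ and $[\eta_s]$ span the intersection of the three-plane with $F^\perp_\R$, which is $\Pi$.

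Finally keep $\Omega$ fixed and move $\omega$ linearly to the form $\omega_1$ of (\ref{eq:omega1}). The triple stays positive, because these forms tame $I$.

During the last two steps every holomorphic curve has class orthogonal to $\Pi$, hence a positive multiple of $F$. As $F$ is primitive, (i) holds. At the end, $\omega_1$ and $\eta$ are parallel self-dual forms of a hyperk\"ahler metric. So $J$ is one of its complex structures, with period plane $\Pi$. The $J$-curves in the class $F$ are the fibers of an elliptic fibration with nodal singular fibers, and they are special Lagrangian for the complex structure with K\"ahler form $\omega_1$. Proposition \ref{proposition:cont} shows that its base is obtained from $B$ by slides. It remains to pull everything back by the Moser isotopy from $\omega$ to $\omega_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:torelli}]
Write $H^2(X,\Z)=U\oplus L$, where $U$ is a hyperbolic plane containing $F$. Given $\mathbf{x}\in L_\R$ with $\mathbf{x}^2>0$, choose a generic plane containing $\mathbf{x}$. The corresponding elliptic K3 surface has a holomorphic form whose real part has class $\mathbf{x}$. Its base has period $\mathbf{x}$. This proves surjectivity.

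Let $B$ and $B'$ have the same period $\mathbf{x}$, for suitable identifications of their lattices with $L$. Choose $b\in\R$ so that every integral class orthogonal to $\mathbf{w}=\mathbf{x}+bF$ is orthogonal to $F$. This excludes only countably many $b$. By Section \ref{section:affine}, both $B$ and $B'$ are bases of nodal Lagrangian fibrations whose symplectic class is $\mathbf{w}$, for suitable markings. By the previous proof we may assume, after slides, that they are the bases of elliptic K3 surfaces with generic period planes. Their holomorphic forms have classes $\mathbf{w}+i\mathbf{a}$ and $\mathbf{w}+i\mathbf{a}'$, and the affine structures are defined by the real parts.

Modulo $F$, the vectors $\mathbf{a}$ and $\mathbf{a}'$ lie on the hyperboloid of square $\mathbf{x}^2$ in $\mathbf{x}^\perp\subset L_\R$, a space of signature $(1,18)$. Replacing the second surface by its complex conjugate if necessary, we put them on the same sheet. The roots orthogonal to $\mathbf{w}$ and $F$ define a locally finite arrangement of walls on this sheet. The reflections in these roots fix $\mathbf{w}$ and $F$, and the group they generate is transitive on chambers. So after changing the second marking, $\mathbf{a}$ and $\mathbf{a}'$ lie in the same chamber.

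Join them by a path $\mathbf{a}_s$ in $\mathbf{w}^\perp\cap F^\perp$, of constant square, which stays over this chamber. By the choice of $b$, no root is orthogonal to $\mathbf{w}+i\mathbf{a}_s$. Over such periods the period map is a bijective local isomorphism on each component of the marked moduli space. So the path lifts to a smooth family of complex structures on the first surface, with holomorphic forms $\omega_s+i\eta_s$ in the classes $\mathbf{w}+i\mathbf{a}_s$. Choose K\"ahler forms $\tau_s$ depending smoothly on $s$.

The class of an irreducible $J_s$-curve lies in $F^\perp\cap\mathbf{w}^\perp\cap\mathbf{a}_s^\perp$, which is negative semi-definite with radical $\R F$. Its square is at least $-2$ and it is not a root. So it is a multiple of $F$, and (i) holds. By the Torelli theorem, the surface at $s=1$ is isomorphic to the second surface, by a map preserving the holomorphic forms up to sign. This map preserves the elliptic fibrations, which are unique, and hence the affine structures on their bases. So (ii) holds, and Proposition \ref{proposition:cont} shows that $B$ and $B'$ are related by slides.
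\end{proof}

\section{Applications}\label{section:app}
Cohomologous hyperk\"ahler forms on the K3 manifold are diffeomorphic. This is a known consequence of the Torelli theorem and Moser's theorem, see \cite{sa}. With Theorem \ref{theorem:kahler}, it gives the symplectic version of the classification of Leung and Symington over the sphere.

\begin{corollary}
Two cohomologous symplectic forms on the K3 manifold which both admit nodal Lagrangian fibrations are diffeomorphic.
\end{corollary}

We close with the prediction of Leung and Yau \cite{ly} studied in \cite{ll}: an elliptic fibration on the mirror should correspond to a second Lagrangian fibration. Mirror symmetry identifies the Picard lattice of the mirror of $(X,\omega,\pi)$ with $\mathbf{x}^\perp\cap L$. On a K3 surface, genus one fibrations are detected by isotropic classes in the Picard lattice.

\begin{corollary}
Let $\pi$ be a nodal Lagrangian fibration of $(X,\omega)$ over $S^2$, with fiber class $F$ and period $\mathbf{x}$. Then $(X,\omega)$ has a nodal Lagrangian fibration with fiber class $F_\star\neq\pm F$ satisfying $F\cdot F_\star=0$ if and only if $\mathbf{x}^\perp\cap L$ contains a non-zero isotropic vector.
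\end{corollary}
\begin{proof}
If such a fibration exists, the image of $F_\star$ in $L$ is a vector of this kind. Conversely, lift a primitive isotropic vector of $\mathbf{x}^\perp\cap L$ to a class $F_\star\in F^\perp$. It is primitive, isotropic and orthogonal to $[\omega]$. By Theorem \ref{theorem:kahler}, $\omega$ is a K\"ahler form of a hyperk\"ahler metric. The positive three-planes containing $[\omega]$ and orthogonal to no root form a connected set, since each root removes a subset of codimension at least two. So we can deform the metric, keeping the class of the K\"ahler form fixed, until its three-plane contains a plane through $[\omega]$ which is generic for $F_\star$. The resulting elliptic fibration is a nodal Lagrangian fibration with fiber class $\pm F_\star$. Moser's theorem transports it to $(X,\omega)$.
\end{proof}

This is the homological part of the prediction. We do not claim that the fibers of the two fibrations can be made to intersect cleanly.

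\end{document}
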